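# AN ARAKELOV INEQUALITY FOR THE R-SPLIT FIBRES OF A VARIATION OF MIXED HODGE STRUCTURE

Claude

*Autonomous unpublished manuscript*

**Abstract**

We bound the stratum on which the $\mathbf R$-split level of a variation of mixed Hodge structure vanishes. Let $E$ be a non-split admissible extension of $\mathbf R(0)$ by a variation of weights $\le -3$ and level $\le \ell$ on a hyperbolic curve $S$. We prove that fewer than $\lfloor(\ell+1)^2/4\rfloor\,|\chi(S)|$ fibres of $E$ split over $\mathbf R$, multiplicities included. The bound depends neither on the rank nor on the monodromy, and no lattice is required. It gives an explicit uniform Manin–Mumford theorem for the regulators of classes in $K_r$, $r\ge2$, which is optimal within a factor of two for families of curves. In rank two we obtain an exact count. Over a base of any dimension, we bound the degree of the stratum in terms of the base and of $\ell$ alone.

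**Keywords**: mixed Hodge structures, $\mathbf R$-split level, normal functions, regulators.
**MSC-class**: 14D07, 14C30, 32G20, 19F27.

**Contents.** 1. Introduction. 2. The $\mathbf R$-split stratum of an extension. 3. A Cauchy–Riemann equation for the obstruction to splitting. 4. Counting $\mathbf R$-split fibres over a curve. 5. Bases of higher dimension, perspectives. Annex: the Schwarz lemma.

## 1 Introduction

A mixed Hodge structure need not be the direct sum of its pure graded pieces, even over the real numbers. Penacchio [Pe] measures this failure by an integer $\alpha\geq 0$, the $\mathbf R$-split level. It is the second Chern class of a Rees bundle on $\mathbf P^2$ (see also [Ka]), and it vanishes exactly when the structure is $\mathbf R$-split. In a variation, $\alpha$ stratifies the base. At the end of [Pe] it is proposed that the strata should be constrained by the topology of the base, and that this should obstruct the existence of variations. The difficulty is that their definition involves both the Hodge filtration and its conjugate, so that the usual theory of degeneracy loci does not apply.

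The stratum $\alpha=0$ also matters for algebraic cycles. For the extension attached to a family of higher Chow cycles, it is the zero locus of Beilinson's regulator, and it contains the torsion points of all orders. The locus of torsion points of a given order is algebraic by Brosnan and Pearlstein [BP]. The positive-dimensional components of the full torsion locus are studied by Kerr and Tayou [KT], using Baldi and Urbanik [BU], and by Gao and Zhang [GZ]. These results do not bound the isolated points. Their finiteness, when they are atypical, belongs to the conjectures of Klingler [Kl], which say nothing about their number.

We show that in weights $\le-3$ this number satisfies an inequality of Arakelov type, with an explicit constant that does not depend on the rank.

$$*$$

The text has four parts and an annex. The first two describe the stratum locally and near the punctures. The third counts its points on a curve, and the fourth treats bases of any dimension.

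$$**$$

Here are the results in more detail. Write $e(S)=-\chi(S)$ for a smooth connected complex algebraic curve $S$, and put
$$\kappa=\kappa(\ell)=\lfloor(\ell+1)^2/4\rfloor\qquad(\ell\ge1).$$
A variation has *level* $\le\ell$ if its Hodge numbers $h^{p,q}$ vanish for $|p-q|>\ell$. We consider admissible extensions of real variations
$$0\to V\to E\to\mathbf R(0)\to0,\qquad V\text{ of weights}\le-3\text{ and level}\le\ell.\tag{1}$$

$\bullet$ The first part (Section 2) defines the locus $Z(E)$ where (1) splits and, on a curve, a multiplicity $m_E(s)$ that is positive exactly on $Z(E)$.

$\bullet$ The second part (Section 3) realizes $Z(E)$, for pure $V$, as the zero set of a section $\sigma$ of a sum of Hodge bundles. This section satisfies $\bar\partial\sigma=-\theta^*\bar\sigma$, where $\theta$ is the Higgs field. The antiholomorphic part of the problem is thus confined to a term of order zero.

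$\bullet$ The third part (Section 4) contains the main result.

**Theorem 1.** *Let $S$ be a curve with $e(S)>0$, and let $E$ be a non-split extension (1) on $S$. Then*
$$\sum_{s\in S}m_E(s)<\kappa\,e(S).$$

If $V$ has rank two, the count is exact under a condition at the punctures (Theorem 2). Theorem 1 has the following consequence.

**Corollary 4.** *Let $X\to S$ be smooth and projective of relative dimension $n\ge1$, with $e(S)>0$, and let $\xi\in CH^p(X,r)_{\mathbf Q}$ with $r\ge2$. The real regulator of $\xi_s$ vanishes either for all $s\in S$ or for fewer than $\kappa(n)e(S)$ points $s$. The same alternative holds for the vanishing of its Abel–Jacobi class with rational coefficients.*

For instance, for a class in $K_2$ of a family of curves of any genus over $\mathbf P^1\setminus\{0,1,\infty\}$, the regulator vanishes everywhere or nowhere. We also obtain obstructions of the kind sought in [Pe] (Corollaries 1 and 2).

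$\bullet$ The fourth part (Section 5) proves a uniform bound in every dimension.

**Theorem 3.** *Let $X\subset\mathbf P^N$ be a smooth connected projective variety, and let $S\subset X$ be the complement of a simple normal crossing divisor. There is a constant $c>0$, depending only on these data, with the following property. For every $\ell$ and every non-split extension (1) on $S$, the set $Z(E)$ is algebraic, and the degrees of its components of codimension $k$ add up to at most $(c\kappa)^k\deg X$.*

$$***$$

**Origin of the methods.** Ulmer and Urzúa [UU] count the tangencies of a section of an elliptic surface with the Betti foliation by adding the local indices of a real-analytic section of a line bundle. This is the closest earlier argument, and Theorem 2 is an analogue of their formula. Theorem 1 concerns a bundle of arbitrary rank, where a curvature inequality replaces the index formula. Equations of the form $\bar\partial\sigma=A\bar\sigma$ are those of the generalized analytic functions of Bers and Vekua [Ve]. Arakelov inequalities for the degrees of Hodge bundles are treated in [Pt]. The Schwarz lemma that we use is not new: see Hu, Lü and Zuo [HLZ, Lemma 4.1]. We prove it in the annex in our normalization. Section 5 uses the standard upper bound for Seshadri constants.

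## 2 The R-split stratum of an extension

### 2.1 Reminders and conventions

All variations are real, unless otherwise stated. They are graded-polarizable and admissible in the sense of [SZ], [Ks], with quasi-unipotent local monodromy. Their bases are smooth and connected. Such variations form an abelian category, stable under tensor operations and pull-back.

Near a puncture of a curve with unipotent monodromy, admissibility has the following consequence. The Hodge filtration extends to subbundles of Deligne's canonical extension, and these induce Schmid's extension on each $Gr^W_k$.

The hypothesis on the weights is used through the equality
$$F^{-1}V_s\cap\overline F{}^{-1}V_s=0.\tag{2}$$
To see it, take a vector of this intersection that lies in $W_k$, with $k\le-3$. Its image in $Gr^W_k$ is zero, since a type $(p,q)$ with $p,q\ge-1$ has weight $\ge-2$. So it lies in $W_{k-1}$, and by descent it is zero.

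### 2.2 Local structure and multiplicities

A splitting of (1) at $s$ is a real vector of $F^0E_s$ that lifts $1$. By (2) there is at most one.

**Definition 1.** Let $Z(E)$ be the set of points at which a splitting exists. For $s\in Z(E)$, let $\epsilon$ be the flat section near $s$ that extends this splitting. If $S$ is a curve, $m_E(s)\geq 1$ is the order of vanishing at $s$ of the image of $\epsilon$ in the holomorphic bundle $E/F^0E$. For $s\notin Z(E)$ we put $m_E(s)=0$.

If $m_E(s)=\infty$, then $\epsilon$ lies in $F^0$ on the whole universal cover. By uniqueness it is invariant under monodromy, and $E$ splits. The multiplicities of a non-split extension are therefore finite.

**Lemma 1.** *Let $S$ have any dimension, and let $s\in Z(E)$. Near $s$, the set $Z(E)$ is the zero set of the holomorphic section $\epsilon \bmod F^0$. In particular $Z(E)$ is a closed complex analytic subset of $S$.*

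*Proof.* Near any point of $S$, choose a flat real lift $\epsilon$ of $1$ and a holomorphic lift $f\in F^0E$. Put $\nu=f-\epsilon$. A point $t$ lies in $Z(E)$ exactly when $\nu(t)\equiv v \bmod F^0V_t$ for some $v\in V_{\mathbf R}$, and the splitting is then $\epsilon+v$.

By (2) the maps $V_{\mathbf R}\to V_{\mathbf C}/F^0V_t$ are injective. Hence $Z(E)$ is closed and real analytic, and $v$ is the restriction to $Z(E)$ of a real-analytic function $v(t)$.

Now take $\epsilon$ as in Definition 1, so that $v(s)=0$. Suppose that $v$ does not vanish on a neighbourhood of $s$ in $Z(E)$. The curve selection lemma gives a real-analytic arc in $Z(E)$, starting at $s$, on which $v$ is not constant. Along this arc $\epsilon+v$ lies in $F^0E$. By Griffiths transversality, the derivative of $v$ lies in $F^{-1}V$. It is real, so it vanishes by (2). This is a contradiction. $\square$

### 2.3 Reduction to a pure variation

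**Lemma 2.** *Let $E$ be a non-split extension (1) on a curve. There are $d\ge3$ and a non-split admissible extension $E'$ of $\mathbf R(0)$ by $Gr^W_{-d}V$ such that $m_E\le m_{E'}$.*

*Proof.* We have $E/W_{-3}=\mathbf R(0)$. Let $d\ge3$ be the least integer such that $E/W_{-d-1}$ is a non-split extension of $\mathbf R(0)$. Then $E/W_{-d}$ has a splitting. Let $E'\subset E/W_{-d-1}$ be the inverse image of the corresponding copy of $\mathbf R(0)$. It is a non-split extension of $\mathbf R(0)$ by $Gr^W_{-d}V$.

Let $s\in Z(E)$. By uniqueness, the image of $\epsilon$ in $E/W_{-d}$ is the global splitting. So its image $\epsilon'$ in $E/W_{-d-1}$ lies in $E'$. By strictness, $E'/F^0$ is a subbundle of $(E/W_{-d-1})/F^0$. Hence $\epsilon'\bmod F^0$ vanishes to order at least $m_E(s)$. $\square$

## 3 A Cauchy–Riemann equation for the obstruction to splitting

In this section $S$ is a curve with $e(S)>0$, the extension $E$ is non-split, and $V$ is pure and polarized of weight $-d\le-3$.

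### 3.1 Hodge bundles

Let $\omega$ be the Poincaré area form, normalized to be the Chern form of the canonical bundle. Then $\int_S\omega=e(S)$. For a form $a=a_0\,dt$ or $a=a_0\,d\bar t$ with values in a Hermitian bundle, define $|a|$ by
$$|a|^2\,\omega=\tfrac{i}{2\pi}|a_0|^2\,dt\wedge d\bar t.$$
Hermitian products are linear in the first variable.

Put $V_j=V^{-j,\,j-d}$. Then
$$\overline{V_j}=V_{d-j},\qquad F^{-p}V=\bigoplus_{j\le p}V_j,\qquad \overline F{}^{-p}V=\bigoplus_{j\ge d-p}V_j .$$
The flat connection decomposes as $\nabla=D+\theta+\theta^*$. Here $D=D'+D''$ is the Chern connection of the Hodge metric on $\bigoplus V_j$. The Higgs field $\theta:V_j\to V_{j+1}\otimes\Omega^1_S$ is holomorphic, and $\theta^*$ is both its adjoint and its complex conjugate. Griffiths' formula [Sc, Lemma 7.18] for the curvature $\Theta$ of $D$ reads
$$\tfrac{i}{2\pi}\langle\Theta v,v\rangle=\big(|\theta v|^2-|\theta^*v|^2\big)\,\omega.\tag{3}$$
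The Schwarz lemma of the annex bounds the operator norm of $\theta$:
$$\|\theta\|^2\le\kappa/2.\tag{4}$$

### 3.2 The section $\sigma$

Choose local lifts $\epsilon$ and $f$ as in the proof of Lemma 1, and put $\nu=f-\epsilon$. This is a holomorphic section of $V$, and $\nabla\nu=\nabla f$ has values in $F^{-1}V$.

**Definition 2.** For $1\le j\le d-1$, let $\delta_j$ be the component in $V_j$ of $\operatorname{Im}\nu=(\nu-\bar\nu)/2i$. Put
$$\sigma=\delta_1+\dots+\delta_{d-2}.$$

Another choice of lifts changes $\nu$ by a real section plus a section of $F^0V$. So the $\delta_j$ are globally defined smooth sections. Their sum is, up to sign, the invariant $\delta$ of Deligne [CKS, Proposition 2.20] for this extension. We have $\bar\delta_j=\delta_{d-j}$, and therefore
$$\bar\sigma=\delta_2+\dots+\delta_{d-1}.$$

**Proposition 1.** *(i) The section $\sigma$ satisfies*
$$D''\sigma=-\theta^*\bar\sigma,\qquad D'\bar\sigma=-\theta\sigma.\tag{5}$$
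*In particular $|D''\sigma|=|\theta\sigma|$.*

*(ii) The zero set of $\sigma$ is $Z(E)$. Let $s\in Z(E)$ and $m=m_E(s)$, and let $t$ be a coordinate centred at $s$. In a smooth frame, $\sigma=t^mw+O(|t|^{m+1})$ for some vector $w\ne0$.*

*Proof.* (i) The $(0,1)$-part of $\nabla\operatorname{Im}\nu$ is $-\overline{\nabla\nu}/2i$. It has values in $\overline F{}^{-1}V=\bigoplus_{j\ge d-1}V_j$. Its components in $V_1,\dots,V_{d-2}$ therefore vanish:
$$D''\delta_j+\theta^*\delta_{j+1}=0\qquad(1\le j\le d-2).$$
Adding these equations gives the first identity. The second is its conjugate.

(ii) Since $d\ge3$, every $\delta_j$ occurs in $\sigma$ or in $\bar\sigma$. So $\sigma(s)=0$ if and only if $\operatorname{Im}\nu(s)\in F^0\oplus\overline F{}^0$. This says that $\operatorname{Im}\nu(s)=\operatorname{Im}x$ for some $x\in F^0V_s$, that is, $f(s)-x$ is real. This is the condition $s\in Z(E)$.

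For $s\in Z(E)$, take $\epsilon$ as in Definition 1. Then $\nu$ vanishes to order $m$ in $V/F^0V=E/F^0E$. After adding to $f$ a section of $F^0V$, we may write $\nu=t^mx(t)$ with $x$ holomorphic and $x(0)\notin F^0$.

In a flat frame, transversality gives $mx+tx'\in F^{-1}V_t$. Hence $x(0)\in F^{-1}V_s$. Its projection to $V_1\oplus\dots\oplus V_{d-2}$ is thus a non-zero vector of $V_1$. The projection of $\overline{x(0)}\in\bigoplus_{j\ge d-1}V_j$ is zero. The expansion follows. $\square$

### 3.3 Behaviour at the punctures

At each puncture fix a local coordinate $t=e^{2\pi iz}$, with $z=x+iy$.

**Lemma 3.** *There is a constant $k$ such that, for $0\le x\le1$ and $y\to\infty$, flat sections of $V$ and of its dual have Hodge norm $O(y^k)$, and $|\sigma|=O(y^k)$.*

*Proof.* A flat section $v$ satisfies $Dv=-(\theta+\theta^*)v$. By (4), $\log|v|$ is Lipschitz for the Poincaré metric when $v\neq0$. The distance from $z$ to a fixed point of the strip is $O(\log y)$. This proves the first assertion.

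For the second, we may replace $t$ by one of its roots and assume that the monodromy $e^{N}$ of $E$ is unipotent. By admissibility, $1$ lifts to a holomorphic section of $F^0$ in the canonical extension. In a flat frame this lift is $f=e^{zN}g(t)$, with $g$ holomorphic at $t=0$. The flat coordinates of $\nu=f-\epsilon$ thus grow polynomially in $y$. Finally $|\sigma|\le|\nu|$. $\square$

## 4 Counting R-split fibres over a curve

### 4.1 An integral formula

We keep the hypotheses of Section 3. Away from $Z(E)$ put
$$u=\frac{\sigma}{|\sigma|},\qquad\beta=\frac{\langle D''\sigma,\sigma\rangle}{|\sigma|^2},$$
and let $\perp$ denote the projection orthogonal to $u$. By (4) and (5),
$$|\beta|^2\le|\theta u|^2\le\kappa/2.$$

For large $Y$, let $S_Y$ be the compact surface obtained by removing the regions $y>Y$ at the punctures. Put
$$M(Y)=\sum_{\text{punctures}}\int_0^1\log|\sigma(x+iY)|\,dx .$$
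If $S$ is compact, then $S_Y=S$ and $M=0$. Call $Y$ *regular* if $\partial S_Y$ contains no zero of $\sigma$. By Proposition 1(ii), the other values form a discrete set, and $M$ is continuous everywhere and smooth at the regular values.

**Proposition 2.** *As $Y\to\infty$ through regular values,*
$$\sum_{s\in S_Y}m_E(s)=\int_{S_Y}K\,\omega+\frac{M'(Y)}{2\pi}+O(1/Y),\tag{6}$$
*where*
$$K=2|\theta u|^2-|\theta^*u|^2-|\beta|^2-|(D'u)^\perp|^2 .$$

*Proof.* Define a real 1-form $\lambda$ on $S\setminus Z(E)$ by $\langle Du,u\rangle=2\pi i\lambda$. Equivalently,
$$2\pi\lambda=\operatorname{Im}\frac{\langle D\sigma,\sigma\rangle}{|\sigma|^2}.$$
We have $d\langle Du,u\rangle=\langle\Theta u,u\rangle-\langle Du\wedge Du\rangle$. The component of $Du$ along $u$ does not contribute to the last term, because $\lambda\wedge\lambda=0$. With (3), this gives
$$-d\lambda=\Big(|\theta u|^2-|\theta^*u|^2+|(D''u)^\perp|^2-|(D'u)^\perp|^2\Big)\omega .$$
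By (5), $|(D''u)^\perp|^2=|\theta u|^2-|\beta|^2$. Hence $-d\lambda=K\omega$.

Near a zero of multiplicity $m$, Proposition 1(ii) gives $D\sigma=m\,\sigma\,dt/t+O(|t|^m)$. So $K$ is bounded there, and $\lambda=\frac m{2\pi}\,d\arg t+O(1)$. Stokes' theorem yields
$$\sum_{s\in S_Y}m_E(s)=\int_{S_Y}K\omega+\int_{\partial S_Y}\lambda .$$

It remains to compute the boundary term. We have
$$\frac{\langle D\sigma,\sigma\rangle}{|\sigma|^2}=\partial\log|\sigma|^2+\beta-\bar\beta .$$
With $\varphi=\log|\sigma|$, this gives
$$2\pi\lambda=\varphi_x\,dy-\varphi_y\,dx+2\operatorname{Im}\beta .$$
The boundary circles are oriented by decreasing $x$, so the first two terms contribute $M'(Y)/2\pi$ to $\int_{\partial S_Y}\lambda$. The form $\beta$ is bounded for the Poincaré metric, and these circles have length $O(1/Y)$. $\square$

### 4.2 The inequality

**Theorem 1.** *Let $S$ be a curve with $e(S)>0$, and let $E$ be a non-split extension (1) on $S$. Then*
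$$\sum_{s\in S}m_E(s)<\kappa\,e(S).$$
*Moreover, if $\theta$ is the Higgs field of $Gr^WV$, then*
$$\sum_{s\in S}m_E(s)\le2\int_S\|\theta\|^2\omega .\tag{7}$$

*Proof.* By Lemma 2 we may assume that $V$ is pure. Lemma 3 gives $M(Y)\le C\log Y$ for large $Y$. Therefore $\liminf M'(Y)\le0$, since otherwise $M$ would grow at least linearly. Letting $Y\to\infty$ in (6) along a suitable sequence, we get
$$\sum_{s\in S}m_E(s)\le\int_S\big(2|\theta u|^2-|\beta|^2\big)\omega.\tag{8}$$
This proves (7). Together with (4), it proves the strict inequality when $\beta$ is not identically zero.

Suppose that $\beta=0$ identically, and write locally $\theta=A\,dt$. By (5), $\langle A\sigma,\bar\sigma\rangle=0$. We differentiate this identity, using (5) and the holomorphy of $A$:
$$0=\frac{\partial}{\partial\bar t}\langle A\sigma,\bar\sigma\rangle=-\langle AA^*\bar\sigma,\bar\sigma\rangle-\langle A\sigma,A\sigma\rangle=-2|A\sigma|^2 .$$
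Thus $\theta u=0$, and (8) gives $\sum m_E(s)=0<\kappa\,e(S)$. $\square$

### 4.3 An exact formula in rank two

**Theorem 2.** *In Theorem 1, suppose that $V$ has rank two and type $\{(-1,-2),(-2,-1)\}$. Let $\deg V_1$ be the integral over $S$ of the Chern form of $V_1=V^{-1,-2}$ for the Hodge metric. Then*
$$\sum_{s\in S}m_E(s)\le\deg V_1\le e(S)/2 .$$
*The first inequality is an equality if the monodromy of $E$ at every puncture is a unipotent Jordan block of size three.*

*Proof.* Here $\sigma$ is a section of the line bundle $V_1$. So $(Du)^\perp=0$, $\theta^*u=0$ and $|\beta|=|\theta u|$. Hence $K\omega=|\theta u|^2\omega$, which is the Chern form of $V_1$ by (3). It is at most $\omega/2$ by (4). Formula (6) now shows that
$$\lim_{Y\to\infty}\frac{M'(Y)}{2\pi}=\sum_s m_E(s)-\deg V_1 .$$
This limit is $\le0$ by Lemma 3. To show that it vanishes, it suffices to prove $M(Y)\ge-C\log Y$.

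Under the hypothesis on the monodromy, $NV$ is a line and $N\epsilon\notin NV$. Let $\mu$ be a real flat linear form on $V$ with kernel $NV$. In the notation of Lemma 3,
$$\nu=(e^{zN}-1)\epsilon+e^{zN}\big(g(t)-\epsilon\big),$$
and so $\mu(\nu)=z\,\mu(N\epsilon)+O(1)$. Since $\operatorname{Im}\nu=\sigma+\bar\sigma$, we obtain
$$\mu(\sigma+\bar\sigma)=y\,\mu(N\epsilon)+O(1).$$
The norm of $\mu$ is $O(y^k)$ by Lemma 3. Thus $|\sigma|\ge y^{-k}$ for large $y$, as required. $\square$

**Remark.** Let $V=R^1\pi_*\mathbf R(2)$ for a family $\pi$ of elliptic curves. The Chern form of $V_1$ is the pull-back of $dx\,dy/4\pi y^2$ from the upper half-plane, so $\deg V_1=\deg(j)/12$. Suppose that the singular fibres are multiplicative, and that a class in $K_2$ has non-zero residue $N\epsilon \bmod NV$ at each of them. If there is at least one such fibre, the real regulator of this class has exactly $\deg(j)/12$ zeros, counted with multiplicity. Theorem 2 is thus also an existence theorem for $\mathbf R$-split fibres.

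### 4.4 The R-split level and rigidity

**Corollary 1.** *Let $H$ be a variation of level $\le\ell$ on a curve with $e(S)>0$. Suppose that any two distinct weights of $H$ differ by at least $3$. Then either $H$ is a direct sum of pure variations, or*
$$\#\{s\in S:\alpha(H_s)=0\}<\ell(\ell+1)\,e(S).$$

*Proof.* Put $B=\operatorname{Hom}(Gr^WH,H)$ and $V=W_{-1}B$. Let $E\subset W_0B$ consist of the maps that induce a scalar on $Gr^WH$. Then $V$ has weights $\le-3$ and level $\le2\ell$, and $E$ is an extension of $\mathbf R(0)$ by $V$.

A splitting of $E$, at a point or over $S$, is a morphism $Gr^WH\to H$ that induces the identity on the graded pieces. So $Z(E)$ is the set of $\mathbf R$-split fibres of $H$, which is the stratum $\alpha=0$ by [Pe]. Apply Theorem 1, noting that $\kappa(2\ell)=\ell(\ell+1)$. $\square$

**Corollary 2.** *(i) On a curve with $e(S)>0$, two extensions (1) with the same $V$ are isomorphic as soon as their fibres are isomorphic, as extensions, at $\kappa\,e(S)$ distinct points.*

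*(ii) Let $0\to V\to E\to\mathbf R\to0$ be a non-split extension of local systems, of any rank, on $\mathbf P^1\setminus\{0,1,\infty\}$. Give one fibre of this sequence the structure of an $\mathbf R$-split extension of $\mathbf R(0)$ by a Hodge structure of type $\{(-1,-2),(-2,-1)\}$. These data do not extend to an admissible variation.*

*Proof.* For (i), apply Theorem 1 to the Baer difference. In (ii) we have $\kappa\,e(S)=1$, so a non-split extension has no split fibre. $\square$

### 4.5 Torsion points and regulators

**Corollary 3.** *Let $E$ be an extension as in (1), with rational coefficients and non-split over $\mathbf Q$, on a curve with $e(S)>0$. Fewer than $\kappa\,e(S)$ of its fibres split over $\mathbf Q$. In particular, fewer than $\kappa\,e(S)$ fibres have a torus as Mumford–Tate group.*

*Proof.* If $E_{\mathbf R}$ is non-split, apply Theorem 1. Otherwise let $\epsilon$ be its flat splitting. If some fibre were split over $\mathbf Q$, then $\epsilon$ would be rational at that point by uniqueness, hence everywhere. This is excluded, so no fibre splits over $\mathbf Q$. For the last assertion, representations of a torus are semisimple. $\square$

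**Corollary 4.** *Let $\pi:X\to S$ be smooth and projective of relative dimension $n\ge1$, with $e(S)>0$, and let $\xi\in CH^p(X,r)_{\mathbf Q}$ with $r\ge2$. The real regulator of $\xi_s$ vanishes either for all $s\in S$ or for fewer than $\kappa(n)e(S)$ points $s$. The same alternative holds for the vanishing of its Abel–Jacobi class with rational coefficients.*

*Proof.* The variation $V=R^{2p-r-1}\pi_*\mathbf Q(p)$ has weight $-r-1\le-3$ and level $\le n$. The class $\xi$ defines an admissible extension of $\mathbf Q(0)$ by $V$, whose fibre at $s$ is the Abel–Jacobi class of $\xi_s$ (see [Sa] and [KT, §2.2]). The real regulator is the class of this fibre with real coefficients. Apply Theorem 1 and Corollary 3. $\square$

**Remark.** Suppose that the data are defined over a number field $L\subset\mathbf C$ and that the regulator is not identically zero. A closed point $s$ of degree $\ge\kappa(n)e(S)$ over $L$ has too many complex conjugates for all of them to be zeros. So $\xi_s$ has non-zero Beilinson regulator at every such point.

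**Example.** Consider the Hesse pencil $x^3+y^3+1=3axy$ over $S=\{a\in\mathbf C:a^3\ne1\}$. Here $e(S)=2$. The tame symbols of $\xi=\{x,y\}$ are sixth roots of unity, so $\xi$ defines a class in $CH^2(X,2)_{\mathbf Q}$. Its real regulator is represented, up to a constant, by
$$\eta=\log|x|\,d\arg y-\log|y|\,d\arg x .$$

For large $a$, consider the loop $|x|=1/2$ on the branch $y\sim(1+x^3)/3ax$. The integral of $\eta$ over it is $2\pi\log|a|+O(1)$, so the regulator is not identically zero. At $a=0$ we have $(-x^3)+(-y^3)=1$, so $\xi_0$ is torsion by the Steinberg relation. By Theorem 1, $a=0$ is the only zero of the regulator on $S$.

Now pull back by a connected étale cover $S'\to S$ of any degree $b$. We get $b$ torsion fibres, while $e(S')=2b$. For $\ell=1$, the constant in Theorem 1 and in Corollaries 3 and 4 therefore cannot be replaced by any number less than $1/2$.

## 5 Bases of higher dimension, perspectives

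Let $X\subset\mathbf P^N$ be smooth, connected and projective of dimension $n$. Let $S=X\setminus\bigcup D_i$ be the complement of a simple normal crossing divisor.

### 5.1 Intersection of the stratum with curves

**Proposition 3.** *There is a constant $c>0$, depending only on $S\subset X\subset\mathbf P^N$, with the following property. Let $E$ be an extension (1) on $S$, and let $C\subset X$ be an irreducible curve with $C\cap S\not\subset Z(E)$. Then*
$$\sum_{s\in C\cap Z(E)}\operatorname{mult}_sC\le c\,\kappa\deg C .$$

*Proof.* Let $\omega_{FS}$ be the Fubini–Study form, of integral $1$ on lines. Let $s_i$ be the canonical section of $\mathcal O(D_i)$, with a smooth metric such that $|s_i|<1$. For small $\varepsilon>0$, the Carlson–Griffiths form [CG]
$$\Omega=\omega_{FS}-\varepsilon\sum_i\tfrac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\log\big(-\log|s_i|^2\big)$$
is a Kähler form of Poincaré type on $S$.

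Cover $X$ by finitely many coordinate polydiscs that meet $S$ in sets $P\cong(\Delta^*)^a\times\Delta^{n-a}$, in such a way that smaller concentric polydiscs still cover $X$. Choose $c$ so that, on each smaller polydisc, $c\,\Omega$ dominates the product Poincaré form of $P$, normalized as in §3.1.

Every tangent vector of $P$ is the image, under a holomorphic map $\Delta\to P$, of a tangent vector of no greater Poincaré length. Hence (4) gives, on every curve mapping to $S$,
$$2\|\theta\|^2\omega\le c\,\kappa\,\Omega .$$
The left side does not depend on the metric chosen on the curve. Moreover $\int_{C\cap S}\Omega=\deg C$ by Stokes' theorem. Indeed, on the normalization, the boundary terms over circles of radius $\rho$ around the punctures are $O(1/|\log\rho|)$.

Let $C'$ be the normalization of $C\cap S$. If necessary, remove finitely many points not lying over $Z(E)$, so that $e(C')>0$. The pull-back $E'$ of $E$ to $C'$ is non-split.

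At a point $s\in Z(E)$ the holomorphic section $\epsilon\bmod F^0$ vanishes. Its pull-back to a branch of $C$ through $s$ therefore vanishes to order at least the multiplicity of that branch. By (7),
$$\sum_s\operatorname{mult}_sC\le\sum_{s'\in C'}m_{E'}(s')\le2\int_{C'}\|\theta\|^2\omega\le c\,\kappa\deg C.\qquad\square$$

### 5.2 Degree of the stratum

**Theorem 3.** *With $c$ as above, for every $\ell$ and every non-split extension (1) on $S$, the set $Z(E)$ is algebraic, and the degrees of its components of codimension $k$ add up to at most $(c\kappa)^k\deg X$.*

*Proof.* By Lemma 1, $Z=Z(E)$ is a closed analytic subset of $S$. It is a proper subset, since otherwise the local flat splittings would glue by uniqueness. For $1\le k\le n$, let $Z_k$ be the union of its irreducible components of codimension $k$.

For almost every linear subspace $\Lambda\subset\mathbf P^N$ of codimension $n-k$, the following hold:

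- the section $T=X\cap\Lambda$ is smooth and connected of dimension $k$;
- the set $\Lambda\cap Z_k$ is discrete;
- $\Lambda$ avoids the sets $Z_k\cap Z_{k'}$ for $k'\ne k$, which have dimension $<n-k$.

The points of $\Lambda\cap Z_k$ are then isolated in $Z\cap T$. Choose $q$ of them and blow them up in $T$. Let $G_1,\dots,G_q$ be the exceptional divisors and $h$ the hyperplane class.

We claim that $c\kappa\,h-\sum G_i$ is nef. It is positive on curves contained in some $G_i$, and on strict transforms of curves that avoid the chosen points. A curve $C\subset T$ through a chosen point satisfies $C\cap S\not\subset Z$, because that point is isolated in $Z\cap T$. So Proposition 3 applies to $C$, and the claim follows.

By Kleiman's theorem [La, Theorem 1.4.9], a nef class has non-negative top self-intersection. Hence $q\le(c\kappa)^k\deg X$.

This bounds $\#(\Lambda\cap Z_k)$ for almost every $\Lambda$. Crofton's formula gives
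$$\int_{Z_k}\omega_{FS}^{\,n-k}\le(c\kappa)^k\deg X .$$
By Bishop's theorem [Bi], a pure-dimensional analytic subset of $S$ of finite volume has analytic closure in $X$. This closure is algebraic by Chow's theorem, and its degree is the integral above. $\square$

By the construction in Corollary 1, Theorem 3 applies to the stratum $\alpha=0$ of any variation whose distinct weights differ by at least $3$ and which is not a sum of pure variations, with $\ell(\ell+1)$ in place of $\kappa$.

### 5.3 Perspectives

**The weights $-1$ and $-2$.** The hypothesis on the weights cannot be weakened. In weight $-1$, every fibre of (1) splits over $\mathbf R$. In weight $-2$, the Kummer extension of parameter $t$ splits over $\mathbf R$ on the whole circle $|t|=1$, and over $\mathbf Q$ at all roots of unity. Our method gives no bound for torsion points in these two weights.

**The best constant.** For $\ell=1$, the best constant in Theorem 1 lies between $1/2$ and $1$. By Theorem 2 it is $1/2$ in rank two and weight $-3$. We do not know its value in general. An improvement would have to use the negative terms of $K$ that were discarded in passing from (6) to (7).

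## Annex: the Schwarz lemma

We prove (4). The argument is Ahlfors' maximum principle, applied to each component of the Higgs field; compare [HLZ, Lemma 4.1].

**Proposition 4.** *Consider a polarized variation of pure Hodge structure of level $\le\ell$ on the unit disc. Number its Hodge bundles $U_0,\dots,U_\ell$, some possibly zero, so that the Higgs field has components $\theta_j:U_{j-1}\to U_j\otimes\Omega^1$. For the Poincaré form normalized as in §3.1,*
$$\|\theta_j\|^2\le j(\ell+1-j)/2 .$$
*In particular $\|\theta\|^2\le\kappa/2$, on the disc and hence on every hyperbolic curve.*

*Proof.* We work on the disc of radius $\rho<1$, with its own Poincaré form $\omega$, and let $\rho\to1$ at the end. The continuous function $\|\theta_j\|^2$ tends to $0$ at the boundary, so it has a maximum $a_j$. Put $a_0=a_{\ell+1}=0$.

Suppose that $a_j>0$, and that it is attained at $s$. Choose unit vectors $v\in U_{j-1}$ and $w\in U_j$ at $s$ that realize the operator norm. Then $|\theta v|^2=|\theta^*w|^2=a_j$.

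Extend $v$ and the linear form $\psi=\langle\cdot,w\rangle$ to holomorphic sections whose covariant derivatives vanish at $s$. The holomorphic 1-form $\psi(\theta_jv)$ does not vanish at $s$, and the function
$$\log|\psi(\theta_jv)|^2-\log|v|^2-\log|\psi|^2$$
has a local maximum there. Apply $\frac i{2\pi}\partial\bar\partial$ and use (3). At $s$ we obtain
$$-1+\big(|\theta v|^2-|\theta^*v|^2\big)-\big(|\theta w|^2-|\theta^*w|^2\big)\le0 .$$
Since $|\theta^*v|^2\le a_{j-1}$ and $|\theta w|^2\le a_{j+1}$, it follows that
$$2a_j-a_{j-1}-a_{j+1}\le1 .$$
This also holds when $a_j=0$. So the sequence $a_j-j(\ell+1-j)/2$ is convex. It vanishes at $j=0$ and at $j=\ell+1$, and is therefore non-positive. $\square$

## References

[Bi] E. Bishop, *Conditions for the analyticity of certain sets*, Michigan Math. J. 11 (1964).

[BP] P. Brosnan, G. Pearlstein, *On the algebraicity of the zero locus of an admissible normal function*, Compositio Math. 149 (2013).

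[BU] G. Baldi, D. Urbanik, *Effective atypical intersections and applications to orbit closures*, preprint (2024).

[CG] J. Carlson, P. Griffiths, *A defect relation for equidimensional holomorphic mappings between algebraic varieties*, Ann. of Math. 95 (1972).

[CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[GZ] Z. Gao, S.-W. Zhang, *Rank of normal functions and Betti strata*, arXiv:2601.11805.

[HLZ] T. Hu, X. Lü, K. Zuo, *Maximal destabilization of direct image sheaves, Arakelov equality and Kobayashi geodesics*, arXiv:2611.39609.

[Ka] M. Kapranov, *Real mixed Hodge structures*, arXiv:0802.0215.

[Kl] B. Klingler, *Hodge loci and atypical intersections: conjectures*, arXiv:1711.09387.

[Ks] M. Kashiwara, *A study of variation of mixed Hodge structure*, Publ. RIMS 22 (1986).

[KT] M. Kerr, S. Tayou, *On the torsion locus of the Ceresa normal function*, arXiv:2406.19366.

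[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Pe] O. Penacchio, *Structures de Hodge mixtes et fibrés sur le plan projectif complexe*, arXiv:math/0307156.

[Pt] C. Peters, *Arakelov-type inequalities for Hodge bundles*, arXiv:math/0007102.

[Sa] M. Saito, *Admissible normal functions*, J. Algebraic Geom. 5 (1996).

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[SZ] J. Steenbrink, S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. 80 (1985).

[UU] D. Ulmer, G. Urzúa, *Bounding tangencies of sections on elliptic surfaces*, arXiv:2002.01906.

[Ve] I. N. Vekua, *Generalized Analytic Functions*, Pergamon, 1962.
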